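# The sharp Poisson–sine transition for 1-d block band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N\times N$ random band matrices made of $n=N/W$ blocks of size $W$ on a ring. The entries are real or complex, and their law has a Gaussian component. Let $W\to\infty$, with $n$ arbitrary. If $N/W^2\to0$, the bulk eigenvalues converge to the sine process and the mass profiles of the eigenvectors become uniform. If $N/W^2\to\infty$, the eigenvalues converge to a Poisson process and the profiles become point masses at independent uniform positions. No rate is required in either case. Ghosal and Remy obtained the two spectral limits for complex Gaussian entries, but only after first passing to the limit at fixed $N/W^2$. The proof rests on two eigenvector estimates that hold in every volume with constant prefactors, and that fix the localization length at $W^2$ up to constants. For $n\le W^{11/10}$ we remove the Gaussian component, for entry laws with all moments and at least four points of support.

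## 1 Introduction

Random band matrices are a standard model for the transition between localized and extended states found by Anderson [And58]. In dimension one, simulations [CMI90] and a supersymmetric calculation [FM91] led to the following conjecture for bulk energies.

1. If $W^2\gg N$, eigenvectors are extended and the local spectrum is that of the GOE or GUE.
2. If $W^2\ll N$, eigenvectors decay on the scale $W^2$ and the local spectrum is Poisson.

Both spectral statements are known when $W^2$ and $N$ are separated by a power or a logarithm [YY, ER, FZ]. Ghosal and Remy [GR] reached the threshold for a complex Gaussian block model. They proved quantum unique ergodicity (QUE) whenever $N/W^2\to0$. They also constructed a limit law when $N/W^2\to\tau\in(0,\infty)$, and showed that its spectral part tends to the sine and Poisson processes as $\tau\to0$ and $\tau\to\infty$. These are iterated limits. They do not determine the spectrum along a given sequence such as $N=W^2(\log\log W)^{\pm1}$, nor the eigenvectors at the Poisson end.

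This paper proves the conjecture for the block model along every sequence and in both symmetry classes.

### 1.1 The model and its observables

Fix $b\in(0,1/2)$ and put $a=1-2b$. Let $n\ge4$. A *block ring* is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H$ with $W\times W$ blocks indexed by $\mathbb Z/n\mathbb Z$. Its only nonzero blocks are $A_k=H_{kk}$, the bonds $B_k=H_{k,k+1}$, and their adjoints. We assume:

- The entries are centered, independent up to symmetry, and satisfy $\mathbb E|H_{xy}|^p\le C_pW^{-p/2}$ for all $p$.
- Off-diagonal entries have variance $a/W$ in $A_k$ and $b/W$ in $B_k$. If $\beta=2$, they satisfy $\mathbb EH_{xy}^2=0$.

The *Gaussian ring* $H^{\rm G}$ has Gaussian entries and diagonal variance $2a/(\beta W)$. For $\beta=2$ it is the model of [GR]. We call $H$ *Gaussian divisible* if
$$H=\sqrt{1-\vartheta}\,H'+\sqrt\vartheta\,H^{\rm G}$$
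for a fixed $\vartheta\in(0,1]$ and an independent block ring $H'$.

Let $P_k$ be the projection on block $k$. A vector $\psi$ has block masses $p_k=\|P_k\psi\|^2$. For a set $Q$ of blocks, $P_Q$ and $p_Q$ denote the corresponding sums. The *profile* of a unit vector is the probability measure on $\mathbb T=\mathbb R/\mathbb Z$ with density $np_k$ on $[k/n,(k+1)/n)$.

Let $(\lambda_\alpha,\psi_\alpha)$ be the eigenpairs of $H$, with profiles $\nu_\alpha$. For $E\in(-2,2)$ put
$$\rho=\rho(E)=\frac{\sqrt{4-E^2}}{2\pi},\qquad u_\alpha=N\rho\,(\lambda_\alpha-E),\qquad \Xi_W=\sum_\alpha\delta_{(u_\alpha,\nu_\alpha)}.$$
Point measures on $\mathbb R\times\mathcal P(\mathbb T)$ carry the vague topology.

### 1.2 Main results

Let $\Xi_0$ be the unit-intensity bulk limit of the GOE or GUE, which we call the sine process, with every point marked by Lebesgue measure. Let $\Xi_\infty=\sum_j\delta_{(u_j,\delta_{x_j})}$, where $(u_j,x_j)$ is a Poisson process on $\mathbb R\times\mathbb T$ with intensity $du\,dx$.

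**Theorem 1.1 (Sharp transition).** *Let $H$ be Gaussian divisible, fix $E\in(-2,2)$, and let $W\to\infty$ with any $n=n(W)\ge4$.*

*(i) If $n/W\to0$, then $\Xi_W\Rightarrow\Xi_0$.*

*(ii) $\Xi_W\Rightarrow\Xi_\infty$ if and only if $n/W\to\infty$.*

For the complex Gaussian ring this completes the phase diagram. With [GR, Theorem 1.3], it shows that $\Xi_W$ converges whenever $n/W$ has a limit in $[0,\infty]$. With the positive profile variance of [GR, Theorem 1.4], it shows that (i) is also an equivalence for that model.

The second theorem is quantitative. For an energy interval $\Delta$, which may be arbitrarily short, put
$$\mathbf E_\Delta F=\frac1{N|\Delta|}\,\mathbb E\sum_{\lambda_\alpha\in\Delta}F(\psi_\alpha).$$
Distances between blocks are cyclic.

**Theorem 1.2 (Eigenvectors in every volume).** *Let $H$ be Gaussian divisible and let $I\subset(-2,2)$ be a compact interval. There are $C,c,W_0>0$ such that, for $W\ge W_0$, $n\ge4$, $\Delta\subset I$, all blocks $k,l$ and all $r\ge1$,*
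$$\mathbf E_\Delta\, n(\sqrt{p_k}-\sqrt{p_l})^2\le C\frac{|k-l|}W,\qquad \mathbf E_\Delta\, n\sqrt{p_kp_l}\le Ce^{-c|k-l|/W},\tag{1.1}$$
$$\mathbf E_\Delta\Big(\sum_k\Big|p_k-\frac1n\Big|\Big)^2\le C\frac nW,\tag{1.2}$$
$$\mathbf E_\Delta\sum_{|k-l|\le r}p_kp_l\le C\Big(\frac rn+\sqrt{\frac rW}\Big),\qquad \mathbf E_\Delta\sum_{|k-l|\ge r}p_kp_l\le Ce^{-cr/W}.\tag{1.3}$$
*Moreover $\mathbf E_\Delta1=|\Delta|^{-1}\int_\Delta\rho+o(1)$ as $W\to\infty$, uniformly in $n$ and $\Delta$.*

By (1.3), a typical eigenvector occupies of order $\min(n,W)$ blocks, that is, $\min(N,W^2)$ sites.

**Theorem 1.3 (No Gaussian component).** *Let $\mathsf Z$ be a real random variable with mean zero, variance one, all moments finite, and at least four points in its support. Let the real coordinates of a block ring be independent multiples of copies of $\mathsf Z$, with diagonal variance $a/W$. Then Theorem 1.1 holds for all sequences with $4\le n\le W^{11/10}$.*

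The conjecture in full generality is not settled here. We do not treat two- or three-point laws, volumes $n>W^{11/10}$ without a Gaussian component, or variance profiles that are not of block form.

### 1.3 Comparison with earlier results

**Delocalized side.** Yau–Yin [YY] and Erdős–Riabov [ER] prove bulk universality when $W^2\ge N^{1+\varepsilon}$, the latter for general entries and profiles. M. and T. Shcherbina [SS] obtain the GUE two-point function on a Gaussian path when $W\ge Cn\log^5n$. Theorem 1.1(i) needs only $W/n\to\infty$.

The QUE bound [GR, Theorem 1.1] concerns one deterministic test at a prescribed rank. The bound (1.2) concerns a prescribed energy, and has the supremum over block tests inside the expectation. Remark 5.2 gives the same strengthening at a prescribed rank.

**Localized side.** Drogin [Dro] proves decay on the scale $W^2$ for real block paths with smooth entries. His prefactor $W^C$ requires $N\gg W^2\log W$. Fan and Zou [FZ] prove Poisson statistics for a real Gaussian ring when $N\gg W^2\log N$. Their ring is Gaussian divisible, so Theorem 1.1(ii) removes the logarithm for $W\to\infty$. It also adds the complex case and the joint law of the localization centers. For the block Anderson model, Yin [Yin] determines the localization length up to factors $W^{\pm\varepsilon}$.

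### 1.4 Proof ideas

**Part I: eigenvectors (Sections 3–6).** We split off a GOE or GUE matrix on two adjacent blocks and study the null vector of the Schur complement there. This device comes from [GR]. So do the matched ports, the one-layer inverse bound and contraction of Section 3, and the vector fields of Section 4.

We add three ingredients. A Wronskian argument, in the spirit of the Liouville theorem of [BCN], shows that boundedly many layers erase any boundary condition. This removes the restriction on $n$. The determinant factor in the law of the null vector is controlled by one spectral gap, for both values of $\beta$. Finally, we telescope $\sqrt{p_kp_l}$ in $k$.

For decay we use Schenker's fluctuation method [Sch, CPSS] with Drogin's rank-one dilation [Dro]. We compare the first moment with a second moment that the Ward identity controls sharply, so no power of $W$ is lost.

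**Part II: eigenvalues (Sections 7–9).** When $n\ll W$, shifting the energy has almost the same effect as shifting one pair of blocks. This is the pair flow of [GR, Section 28], a relative of the mean-field reduction of [BEYY].

When $n\gg W$, we count the eigenvalues located in an arc by an integer spectral shift. A homotopy argument shows that this integer is, with high probability, a function of the entries near the arc.

## 2 Notation and inputs

This section fixes conventions and records the counting estimate and exact identities used throughout.

Constants depend on $\beta,b,\vartheta,I$ and the moment bounds. They never depend on $n$, on $E\in I$, or on the deterministic matrices $X,K,T$ below. The width $W$ is large. "Self-adjoint" means real symmetric when $\beta=1$. We write $\langle\cdot\rangle$ for the normalized trace, $\langle M\rangle_k=W^{-1}\operatorname{Tr}P_kM$, and $\mathcal N_-$ for the number of negative eigenvalues. We use the standard fact that $\|A_k\|$ and $\|B_k\|$ have bounded moments of every order.

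### 2.1 Counting

**Theorem 2.1** ([PSSS, Theorems 2 and 3]). *Let $M$ be a deterministic self-adjoint $D\times D$ matrix plus a direct sum of independent normalized GOE or GUE blocks. The $r$-th factorial moment of the number of its eigenvalues in an interval $\Delta$ is at most $(CD|\Delta|)^r$.*

We apply this conditionally on everything except the Gaussian parts of some diagonal blocks. Suppose $M$ is self-adjoint except for some diagonal terms with negative imaginary part, and block $k$ has its independent Gaussian part $A^{\rm G}$. Then
$$\mathbb E\operatorname{Im}\operatorname{Tr}P_kM^{-1}\le CW.\tag{2.1}$$
Indeed, the Schur complement on block $k$ is $A^{\rm G}+F-iY$ with $Y\succeq0$. The function $\omega\mapsto\operatorname{Im}\operatorname{Tr}(A^{\rm G}+F-\omega Y-i\varepsilon)^{-1}$ is bounded and harmonic in the upper half-plane $\mathbb H$. Its expectation is at most $CW$ for real $\omega$, hence also at $\omega=i$. Fatou's lemma removes $\varepsilon$. This averaging is also from [PSSS].

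### 2.2 The zero-mode measure

Let $M$ be a self-adjoint Gaussian matrix with nondegenerate diagonal, plus an independent self-adjoint matrix. Write $M=M^0+\xi$, where the scalar $\xi$ is a centered Gaussian with density $\varphi$, independent of $M^0$. Define
$$\mu_M[F]=\mathbb E\sum_j\varphi(\lambda_j(M^0))\,F(\psi_j(M^0)).\tag{2.2}$$
This gives a meaning to $\mathbb E\sum_j\delta(\lambda_j)F(\psi_j)$. Consider the hypersurface on which a simple eigenvalue $\lambda$ vanishes. By the area formula, $\mu_M[F]$ is the integral of $F$ times the Gaussian density over this hypersurface, against $dS/|\nabla\lambda|$. In particular it is linear in that density.

For a block projection $P$, let $M_P$ be the Schur complement of $M$ on $\operatorname{Ran}P$. Let $\mathcal Lv$ be the extension of $v\in\operatorname{Ran}P$ that satisfies $(1-P)M\mathcal Lv=0$.

**Lemma 2.2.** *Let $f,F\ge0$.*

*(a) $\mathbb E\sum_jf(\lambda_j)F(\psi_j)=\int f(x)\,\mu_{M-x}[F]\,dx$.*

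*(b) If $F$ is homogeneous of degree two, then $\mu_M[F1_{P\psi\ne0}]=\mu_{M_P}[F(\mathcal Lv)]$. In particular $\mu_M[\|P\psi\|^2]\le C\operatorname{rank}P$.*

*(c) If $D_t$ is a deterministic self-adjoint $C^1$ family, the probability that $M+D_t$ is singular for some $t$ is at most $\int\mu_{M+D_t}[|\psi^*\dot D_t\psi|]\,dt$.*

*Proof.* For (a), integrate out $\xi$.

For (b), apply the area formula in the direction $P$ in place of the identity. The matrices $M+xP$ and $M_P+x$ are singular at the same $x$. Their zero eigenvalues move at speeds $\|P\psi\|^2$ and $1$, and $\mathcal Lv=\psi/\|P\psi\|$. The final bound is Theorem 2.1 for $M_P$.

For (c), the probability that $-\xi$ lies in the range of $t\mapsto\lambda_j(M^0+D_t)$ is at most $\int\varphi(\lambda_j)|\dot\lambda_j|\,dt$. ∎

We abbreviate $\mu_{H-E}$ to $\mu_E$.

### 2.3 Ports and the exposed pair

Put
$$m=\tfrac12\big(-E+i\sqrt{4-E^2}\big),\qquad z=E+(1-b)m,$$
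so that $|m|=1$ and $-1/m=E+m$. For an arc $\Omega$ whose two neighboring blocks form the set $\partial$, define
$$X_\Omega=-H_{\partial\Omega}(H_\Omega-E)^{-1}H_{\Omega\partial},\qquad \mathcal G_\Omega=\begin{pmatrix}-z&H_{\partial\Omega}\\H_{\Omega\partial}&H_\Omega-E\end{pmatrix}^{-1}.$$
The blocks with diagonal $-z$ are called *ports*. The port part of $\mathcal G_\Omega$ is $(X_\Omega-z)^{-1}$. The Ward identity $\mathcal GP_\partial\mathcal G^*=\mathcal G^*P_\partial\mathcal G=\operatorname{Im}\mathcal G/\operatorname{Im}z$ and (2.1) give
$$Z_Q:=\|P_Q\mathcal G_\Omega P_\partial\|_{\rm HS}=\|P_\partial\mathcal G_\Omega P_Q\|_{\rm HS},\qquad \mathbb EZ_Q^2\le CW|Q|.\tag{2.3}$$

Now let $S=\{k,k+1\}$, $\Omega=S^c$, $d=2W$ and $s=\vartheta\min(a,b)$. Write $H_{SS}=V+G$, where $G$ is an independent GOE or GUE matrix with off-diagonal variance $s/d$. The Schur complement of $H-E$ on $S$ is $K+G$, where
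$$K=X_\Omega+V-E.$$
For deterministic $K$ put $\pi_K=\mu_{K+G}$ and $\|T\|_K=\|T(K-i)^{-1}\|_{\rm HS}$. Since $\mathcal L=\mathcal G_\Omega P_\partial(X_\Omega-z)$, Lemma 2.2(b) gives
$$\mu_E[F1_{p_S>0}]=\mathbb E\,\pi_K[F(\mathcal Lv)],\qquad \pi_K[1]\le Cd,\qquad \|P_Q\mathcal L\|_K\le(C+\|V\|)Z_Q.\tag{2.4}$$
Here $V$ is independent of $Z_Q$.

## 3 Matched boundary traces at all lengths

This section shows that the block traces seen by the exposed pair are within $O(W^{-1})$ of $m$, however long the ring is. We first study systems with boundedly many blocks. We then prove that one layer contracts a small error, and that several layers make any error small.

Extending an arc by one block at each end replaces $X$ by
$$X^{(1)}=-B(A-E+X)^{-1}B^*,$$
where $A$ and $B$ each consist of two new blocks. Let $X^{(L)}$ be the result of $L$ such layers. For matrices on two blocks put
$$\delta(X)=\max_i|\langle(X-z)^{-1}\rangle_i-m|,\qquad \epsilon(K)=\max_i|\langle(K-sm)^{-1}\rangle_i-m|.$$

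**Theorem 3.1.** *Fix $\epsilon_0>0$.*

*(a) For all $n\ge4$, $\mathbb E\,\epsilon(K)^2\le CW^{-2}$ and $\mathbb P(\epsilon(K)>\epsilon_0)\le Ce^{-cW}$.*

*(b) There is $L\ge2$ such that the probability bound holds for $K=X^{(L)}+V-E$, uniformly over all self-adjoint $X$.*

### 3.1 Systems of bounded size

Let $\mathcal M$ be one of the following matrices, with $X$ deterministic and $L$ fixed.

- (S1) Two chains with levels $0,\dots,L$. Level $0$ consists of ports, and $X$ is added on level $L$. The port part of the inverse is $(X^{(L)}-z)^{-1}$.
- (S2) Two ports joined by one bond, or through one block.
- (S3) The matrix $X+V-E-sm$.

Put $\mathcal G=\mathcal M^{-1}$ and $m_k=\mathbb E\langle\mathcal G\rangle_k$. Let $\mathcal S$ act on block $k$ as the scalar $\sum_l\sigma_{kl}m_l$, where $\sigma_{kl}/W$ is the off-diagonal entry variance in block $(k,l)$ of $\mathcal M$.

**Lemma 3.2.** *The following hold, with constants depending on $L$.*

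*(a) $\mathbb E\|\mathcal G\|^p\le C_p$ for $W\ge W_0(p)$.*

*(b) $\operatorname{Var}\langle\mathcal G\rangle_k\le CW^{-2}$.*

*(c) There is a deterministic $\bar{\mathcal G}$ with $\langle\bar{\mathcal G}\rangle_k=m_k+O(W^{-1})$ and $\|(\mathbb E\mathcal M-\mathcal S)\bar{\mathcal G}-1\|\le C/W$.*

*(d) For a port, or a block of (S3), $\mathbb P(|\langle\mathcal G\rangle_k-m_k|>\varepsilon)\le4e^{-c\varepsilon^2W}$.*

*Proof. Step 1: the inverse.* For (S3) the bound is deterministic. Otherwise let $\|\psi\|=1$ and $\varepsilon=\|\mathcal M\psi\|\le1$. Taking $\operatorname{Im}\psi^*\mathcal M\psi$ shows that the port part of $\psi$ has norm at most $C\sqrt\varepsilon$. It suffices to prove
$$\|\psi_{k+1}\|\le\Lambda\,(\varepsilon+\|\psi_{\le k}\|),\tag{3.1}$$
where subscripts denote levels and $\Lambda$ has bounded moments and does not depend on $\psi$. Iteration then gives $1\le\Lambda'\sqrt\varepsilon$.

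Let $M'$ be the restriction of $\mathcal M$ to the levels above $k$, and let $j=\lfloor W/8\rfloor$. Let $\mathcal E$ be the span of the $j$ eigenvectors of $M'$ with eigenvalues nearest to zero, and let $\gamma$ be the modulus of the next eigenvalue. Theorem 2.1 gives $\mathbb P(\gamma<t)\le(Ct)^{j+1}$.

Let $B$ be a bond from level $k$ to a block of level $k+1$. Let $\gamma'$ be its least singular value on the projection of $\mathcal E$ to that block. This subspace is independent of $B$. For a fixed unit vector $v$, the Gaussian part gives $\mathbb P(\|Bv\|\le2t)\le(Ct)^{\beta W}$. A $t^2$-net therefore gives
$$\mathbb P(\gamma'<t)\le\mathbb P(\|B\|>1/t)+(Ct)^{W/2}\qquad(t\le1).$$
So $1/\gamma$ and $1/\gamma'$ have bounded moments.

The rows of $\mathcal M\psi$ bound both $\|M'\psi_{>k}\|$ and $\|B\psi_{k+1}\|$ by an expression like the right side of (3.1). Finally, the part $\psi'$ of $\psi$ on the chosen block satisfies
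$$\|\psi'\|\le\frac{\|B\psi'\|}{\gamma'}+\Big(1+\frac{\|B\|}{\gamma'}\Big)\frac{\|M'\psi_{>k}\|}{\gamma}.$$
This proves (3.1).

*Step 2: non-Gaussian entries.* Let $\Delta_e$ carry one entry $e=\{x,y\}$ of the non-Gaussian part, and let $\mathcal G_e$ be the inverse without it. Step 1 applies to $\mathcal G_e$, and
$$\mathcal G=\sum_{j\le3}(-\mathcal G_e\Delta_e)^j\mathcal G_e+(\mathcal G_e\Delta_e)^4\mathcal G.$$
The term of order $j\ge1$ contributes $O(W^{-1-j/2})$ to $\langle\mathcal G\rangle_k$ in $L^2$. For odd $j$, each monomial contains an $(x,y)$ or $(y,x)$ entry of $\mathcal G_e$ or of $\mathcal G_eP_k\mathcal G_e$. Let $\kappa_e$ be the largest $L^2$ norm of these entries. Restoring $\Delta_e$ changes them by $O(W^{-1/2})$, so $\sum_e\kappa_e^2\le CW$ by (a).

The Efron–Stein inequality bounds the variance due to these entries by $C\sum_e(W^{-3}\kappa_e^2+W^{-4})$. The Poincaré inequality bounds the variance due to the Gaussian part by $CW^{-3}\mathbb E\|\mathcal GP_k\mathcal G\|_{\rm HS}^2$. This proves (b).

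Next replace each entry of $H'$, independently with probability $t$, by that of a Gaussian ring. Differentiate the mean in $t$. Orders one and two cancel off the diagonal, and order one cancels on it. The derivative is thus at most
$$C\sum_e(W^{-5/2}\kappa_e+W^{-3})+CW\cdot W^{-2}\le C/W.$$

*Step 3: the mean equation.* Let $\bar{\mathcal G}$ be the mean of $\mathcal G$ at $t=1$. Apply Gaussian integration by parts to $\mathbb E\mathcal M\mathcal G=1$. The errors are covariances of block traces with $\mathcal G$ and, if $\beta=1$, a term of norm $O(W^{-1}\mathbb E\|\mathcal G\|^2)$. By (a), (b) and Step 2, this proves (c). The Gaussian calculus is justified by using $\mathcal M-i\varepsilon$, whose inverse has norm at most $2\|\mathcal G\|$.

For (d), resampling one row and column changes the bounded matrix $P_k\mathcal GP_k$ by rank at most two. Apply the bounded differences inequality to the $O(W)$ rows. ∎

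### 3.2 Contraction and loss of the boundary condition

Let $\varrho$ be the hyperbolic distance on $\mathbb H$, and put
$$h(w)=\frac{|w-m|^2}{\operatorname{Im}w}=4\operatorname{Im}m\,\sinh^2\frac{\varrho(w,m)}2,\qquad \phi(w)=-\frac1{z+bw}.$$
The function $h$ is convex. It is invariant under $w\mapsto-1/(E+w)$, an isometry fixing $m$. Hence
$$h(\phi(w))=h((1-b)m+bw)\le b\,h(w).\tag{3.2}$$

**Lemma 3.3.** *There are $q<1$ and $\delta_0>0$ such that the following holds if $\delta(X)\le\delta_0$. The port means of (S1) with $L=1$ are within $q\delta(X)+C/W$ of $m$. The means of (S3) are within $C\delta(X)+C/W$ of $m$.*

*Proof.* The maps
$$f_i(\omega_1,\omega_2)=\big\langle(X-E-(1-b)\operatorname{diag}(\omega_1,\omega_2))^{-1}\big\rangle_i$$
are holomorphic from $\mathbb H^2$ to $\mathbb H$, and $|f_i(m,m)-m|\le\delta(X)$.

We use Lemma 3.2(c). In (S1), the port means are $\phi$ of the level-one means, up to $O(W^{-1})$. So their imaginary parts are bounded below. In both systems, the non-port means are then within $O(W^{-1})$ of numbers $v_i=f_i(\omega')$, where $\operatorname{Im}\omega_i'\ge c$, $\omega'=\omega+O(W^{-1})$, and
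$$(1-b)\omega_i=\begin{cases}av_i+b\phi(v_i)&\text{in (S1)},\\ sm+(a-\frac s2)v_i+(b-\frac s2)v_{3-i}&\text{in (S3)}.\end{cases}$$

Let $\varrho_v,\varrho_\omega,\varrho_X$ be the maxima over $i$ of the distances from $m$ to $v_i$, $\omega_i$ and $f_i(m,m)$. The Schwarz–Pick lemma on $\mathbb H^2$ gives
$$\varrho_v\le\varrho_\omega+\varrho_X+C/W.\tag{3.3}$$
By convexity and (3.2), $\max_ih(\omega_i)\le(1-c)\max_ih(v_i)$. Therefore $\varrho_v-\varrho_\omega\ge c\min(\varrho_v,1)$, and $\varrho_v\le C(\delta(X)+W^{-1})$. This settles (S3).

In (S1) we may now linearize at $m$. We have $\phi'(m)=bm^2$. The derivative of $\omega_i$ in $v_i$ has modulus
$$\kappa=\frac{|a+b^2m^2|}{1-b}<\frac{a+b^2}{1-b}=1-b,$$
uniformly on $I$, because $m^2\ne1$. Then (3.3) gives
$$|\phi(v_i)-m|\le\Big(\frac b{1-\kappa}+C\delta_0\Big)\delta(X)+\frac CW.\qquad∎$$

**Lemma 3.4.** *The port means of (S1) satisfy $\limsup_{W\to\infty}\sup_{X,E}|m_0-m|^2\le C/L$, with $C$ independent of $L\ge2$.*

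*Proof.* Take a subsequence along which $E$ and the means $m_0,\dots,m_L$ of one chain converge. By Lemma 3.2(c), the limits satisfy
$$-1/m_0=z+bm_1,\qquad -1/m_k=E+am_k+b(m_{k-1}+m_{k+1})\quad(1\le k<L).$$
Taking imaginary parts shows inductively that $\operatorname{Im}m_k>0$ for $k<L$. It also gives $a|m_k|^2\le1$ for $1\le k<L$. So $x_k=|m_k-m|$ and $y_k=\sqrt{\operatorname{Im}m_k}$ are bounded for $k<L$, independently of $L$.

Subtracting the equation for $m$, and using concavity of the square root, we get
$$x_k\le|m_k|\,(ax_k+bx_{k-1}+bx_{k+1}),\qquad y_k\ge|m_k|\,(ay_k+by_{k-1}+by_{k+1}).$$
Hence the Wronskian $w_k=x_{k+1}y_k-x_ky_{k+1}$ is nondecreasing. At the port, $x_0=b|m_0|x_1$ and $y_0\ge|m_0|((1-b)\sqrt{\operatorname{Im}m}+by_1)$, so $w_0\ge cx_0$. If $x_0>0$, then all $x_k$ are positive and
$$\frac{y_0}{x_0}\ge\sum_{k=0}^{L-2}\Big(\frac{y_k}{x_k}-\frac{y_{k+1}}{x_{k+1}}\Big)=\sum_{k=0}^{L-2}\frac{w_k}{x_kx_{k+1}}\ge c(L-1)x_0.\qquad∎$$

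*Proof of Theorem 3.1.* Let $X_\ell$ be the matrix $X_\Omega$ of an arc of $\ell$ blocks, and let $X_0$ be a single bond between the ports. Then $X_{\ell+2}=X_\ell^{(1)}$.

The cases $\ell=0,1$ are the systems (S2). There all means lie in a compact subset of $\mathbb H$. By Lemma 3.2(c) and (3.2), $\sqrt h$ at a port is at most $\sqrt b$ times its value at the neighboring block, plus $C/W$. At the middle block, if there is one, convexity gives $\sqrt h\le\sqrt{a+2b^2}\sqrt h+C/W$. So all means are $m+O(W^{-1})$.

Fix a small $\varepsilon>0$. By Lemmas 3.4 and 3.2(d), there is $L$ with $\mathbb P(\delta(X^{(L)})>\varepsilon)\le Ce^{-cW}$ for every $X$. This covers $X_\ell$ for $\ell\ge2L$. The finitely many shorter arcs satisfy the same bound, by (S2) and Lemmas 3.3 and 3.2(d).

Since $\delta$ is bounded, Lemmas 3.3 and 3.2(b) now give
$$\|\delta(X_{\ell+2})\|_{L^2}\le q\|\delta(X_\ell)\|_{L^2}+C/W.$$
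Thus $\|\delta(X_\ell)\|_{L^2}\le C/W$ for every $\ell$. The statements for (S3) transfer all these bounds to $\epsilon(K)$. ∎

## 4 The null vector of a fresh Gaussian block

Here $K$ is deterministic. We bound the covariance of the null vector under $\pi_K$, show that its mass is balanced between the two blocks, and identify the local spectrum of $K+G$.

For $R=(K-sm)^{-1}$, the Ward identity and Jensen's inequality give
$$\operatorname{Re}(1-s\langle R^2\rangle)=1-s\langle|R|^2\rangle+2s\langle(\operatorname{Im}R)^2\rangle\ge2s(\operatorname{Im}m)^2-C\epsilon(K).$$
By the implicit function theorem, there are $\epsilon_0,r_0>0$ with the following property. If $\epsilon(K)\le\epsilon_0$ and $|w|\le2r_0$, then
$$\zeta(w)=w+s\langle(K-\zeta(w))^{-1}\rangle\tag{4.1}$$
has a solution $\zeta(w)=sm+O(\epsilon(K)+|w|)$, with $\operatorname{Im}\zeta(w)\ge\frac34s\operatorname{Im}m$. We call such $K$ *regular*. From now on $L$ is the constant of Theorem 3.1(b) for this $\epsilon_0$. Let $J=P_k-P_{k+1}$.

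**Theorem 4.1.** *For regular $K$ and every matrix $T$ with $d$ columns,*
$$\pi_K[\|Tv\|^2]\le C\|T\|_K^2,\tag{4.2}$$
$$\big|\pi_K[(v^*Jv)^i\,\|Tv\|]\big|\le C\big(d^{-1/2}+d^{1/2}\epsilon(K)\big)\|T\|_K\qquad(i=1,2).\tag{4.3}$$
*For arbitrary self-adjoint $K$, (4.2) holds with $Cd$ in place of $C$.*

### 4.1 The local spectrum

Put $g(w)=\langle(K+G-w)^{-1}\rangle$ and $w=x+i\eta$. Theorem 2.1 and Minkowski's inequality give
$$\|\operatorname{Im}g(w)\|_{L^p}\le C_p\qquad(\eta\ge1/d).\tag{4.4}$$
Let $\gamma(M)$ be the third smallest modulus of an eigenvalue of $M$. The next proof follows the dyadic scheme of [ESY].

**Lemma 4.2.** *For regular $K$, $|x|\le r_0$, $0<\eta\le r_0$ and fixed $\varepsilon,p>0$,*
$$\mathbb P\big(|w+sg(w)-\zeta(w)|>\varepsilon\big)\le C_{\varepsilon,p}(d\eta)^{-p}.$$
*Moreover $d\gamma(K+G)$ has bounded moments of every order.*

*Proof.* We may assume that $\varepsilon$ is small and $d\eta$ is large. Put $\omega=w+sg(w)$ and $y_0=\min(r_0/2,\frac14s\operatorname{Im}m)$.

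*Step 1: the approximate equation.* Diagonalize $K$. Let $R$ be the resolvent of $K+G$, let $R^{(i)}$ be that of its $i$-th minor, and let $y$ be the deleted column. Then
$$R_{ii}=(K_{ii}-\omega-Z_i)^{-1},\qquad Z_i=y^*R^{(i)}y-sg-G_{ii}.$$
Interlacing, Gaussian moments, the Ward identity and (4.4) give $\|Z_i\|_{L^p}\le C_p(d\eta)^{-1/2}$.

Also $|R_{ii}|^{-1}\ge\eta+y^*(\operatorname{Im}R^{(i)})y$. Given the minor, this is $\eta$ plus a weighted sum of squared Gaussians with weights at most $1/(d\eta)$. If $\operatorname{Im}\omega\ge y_0$, its conditional mean is at least $y_0/2$, so its negative moments are bounded. Since $R_{ii}-(K_{ii}-\omega)^{-1}=R_{ii}Z_i(K_{ii}-\omega)^{-1}$, we get
$$\big\|\big(\omega-w-s\langle(K-\omega)^{-1}\rangle\big)1_{\operatorname{Im}\omega\ge y_0}\big\|_{L^p}\le C_p(d\eta)^{-1/2}.$$

*Step 2: stability.* If $\operatorname{Im}\omega\ge y_0$ and this residual is small enough, then $|\omega-\zeta(w)|\le\varepsilon$. Otherwise Montel's theorem would produce a holomorphic self-map of $\mathbb H$ that has two fixed points and is bounded on $\{\operatorname{Im}\omega\ge1\}$. This contradicts the Schwarz lemma.

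*Step 3: descent.* Consider the heights $2^j\eta\le r_0$. At the largest one, $\operatorname{Im}\omega\ge y_0$ holds trivially. Halving the height at most halves $\operatorname{Im}\omega$, so the conclusion at one height gives $\operatorname{Im}\omega\ge y_0$ at the next. The failure probabilities form a geometric series.

*Step 4: the gap.* If $d\gamma(K+G)>t^2$ with $t\ge1$, then
$$\operatorname{Im}g(it/d)\le\frac2t\big(1+\operatorname{Im}g(it^2/d)\big).$$
For $t\le r_0d$ this has probability $O(t^{-p})$, by the first assertion and (4.4). For larger $t$ use $\gamma(K+G)\le\gamma(K)+\|G\|$. Here $\gamma(K)\le C$, because $s\langle|K-\zeta(0)|^{-2}\rangle=1$. ∎

**Lemma 4.3.** *Suppose $\epsilon(K)\to0$ and $\|K\|\le d^2$. Then the eigenvalues of $d\rho\,(K+G)$ converge to the sine process, and $\pi_K[1]=d(\rho+o(1))$.*

*Proof.* We use the following case of [LSY, Theorem 2.2]. Let $M$ have polynomially bounded norm and Stieltjes transform $g_M$, with $c\le\operatorname{Im}g_M\le C$ for $|x|\le d^{-1/8}$ and $d^{-3/4}\le\eta\le10$. Let $t=d^{-1/2}$. Then the correlation functions of $M+\sqrt t\,\mathrm{GOE}$ at zero, unfolded by the free convolution density there, converge vaguely to those of the sine process. The complex version is stated in the remark after that theorem. For $\beta=2$ the present lemma also follows directly from the fixed-variance kernel asymptotics of [GR, Theorem 2.13].

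Let $M$ be $K$ plus a part of $G$ with variance parameter $s-t$. Lemma 4.2 holds unchanged for this variance. With a polynomial net, it shows that with probability tending to one, $M$ satisfies the hypothesis and $g_M=m+o(1)$ for $|x|\le d^{-1/8}$, $d^{-3/4}\le\eta\le d^{-1/8}$. By Rouché's theorem, the solution of $\omega=tg_M(\omega)$ is $t(m+o(1))$. So the free convolution density is $\rho+o(1)$. Theorem 2.1 then gives convergence of the point process and of its mean measure.

Finally split $G$ into two independent halves. Apply Theorem 2.1 to one, and extract the scalar part of the other. The rescaled mean density is then a bounded function convolved with a Gaussian of width of order one. It is equicontinuous, so it converges at zero. ∎

### 4.2 The determinant factor

Let $B_v$ be the compression of $K+G$ to $v^\perp$. The equation $Gv=-Kv$ constrains coordinates independent of $B_v$, and its Jacobian in $v$ is $|\det B_v|^\beta$. By the Kac–Rice formula, $\pi_K$ has a density on the unit sphere proportional to
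$$\exp\Big\{-\frac{\beta d}{2s}\Big(\|Kv\|^2-\frac{(v^*Kv)^2}2\Big)\Big\}\,\mathfrak Z(v),\qquad \mathfrak Z(v)=\mathbb E|\det B_v|^\beta.\tag{4.5}$$
Given $v$, the law of $B_v$ is tilted by $|\det B_v|^\beta$. We write $\mathbb E_v$ for the tilted expectation.

An eigenpair $(\lambda,v)$ of $K+G^0$ satisfies $\|Kv\|\le\|G^0\|+|\lambda|$. So (2.2) gives, for every $K$,
$$\pi_K\big[(1+\|Kv\|^2)1_{\|Kv\|>5}\big]\le Ce^{-cd}.\tag{4.6}$$

**Lemma 4.4.** *For regular $K$ and fixed $C_0$, $\pi_K[\|\nabla\log\mathfrak Z\|^21_{\|Kv\|\le C_0}]\le Cd$.*

*Proof.* Moving $v$ in a direction $e\perp v$ changes the compression of $K$ at rate $-(ef^*+fe^*)$, where $f$ is the projection of $Kv$ on $v^\perp$. Hence
$$\|\nabla\log\mathfrak Z\|\le4\|Kv\|\,\|\mathbb E_vB_v^{-1}\|.$$

Fix a unit vector $e\perp v$. Let $B'$ be the minor of $B_v$ without $e$, and let $\sigma$ be the scalar Schur complement. Then $e^*B_v^{-1}e=1/\sigma$ and $\det B_v=\sigma\det B'$. Let $\mathbb E'$ integrate the Gaussian row $e$ with $B'$ fixed. For $\beta=1,2$ we have $\mathbb E'|\sigma|^{\beta-1}\le\mathbb E'|\sigma|^\beta/\mathbb E'|\sigma|$. Therefore
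$$\mathbb E_v|\sigma|^{-1}\le\mathbb E_v\big[1/\mathbb E'|\sigma|\big].$$
Now $\sigma$ is a quadratic polynomial in that row. Hypercontractivity and interlacing give
$$\mathbb E'|\sigma|\ge c(\mathbb E'\sigma^2)^{1/2}\ge\frac cd\|B'^{-1}\|_{\rm HS}\ge\frac c{d\,\gamma(0\oplus B_v)}.$$

It remains to integrate $(d\gamma)^2$ against the zero-mode measure. Let $\lambda_j$ be the eigenvalues of $K+G^0$, and recall that $\xi$ is of order $1/d$. By (2.2), the integral is at most
$$\mathbb E\sum_j\varphi(\lambda_j)\,d^2\big(\gamma(K+G^0)+|\lambda_j|\big)^2\le Cd\,\mathbb E\big[(1+d\gamma(K+G))^2(1+d|\xi|)^4\operatorname{Im}g(i/d)\big].$$
This is $O(d)$ by Lemma 4.2 and (4.4). ∎

### 4.3 Proof of Theorem 4.1

The last assertion follows from (4.6) and $\pi_K[1]\le Cd$. Now let $K$ be regular, and put
$$\zeta=\zeta(0),\qquad \Gamma=s|K-\zeta|^{-2},\qquad K_0=K-2\operatorname{Re}\zeta,\qquad u=v^*\Gamma^{-1}v,\qquad y=v^*K_0v.$$
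Equation (4.1) gives $\langle\Gamma\rangle=1$ and $\langle\Gamma K_0\rangle=0$. The matrix $\Gamma$ is comparable to $(K^2+1)^{-1}$. The density (4.5) is proportional to $\exp\{-\frac{\beta d}2(u-\frac{y^2}{2s})\}\mathfrak Z$.

Let $\chi$ be a smooth cutoff in $u$ with bounded support, equal to one when $\|Kv\|\le5$. On its support, $\|Kv\|\le C$ and $v^*\Gamma v\ge1/u\ge c$.

*Step 1: integration by parts.* Call a self-adjoint $A$ admissible if $\|\Gamma A\|\le C$, and $|v^*Av|\le C$ on the support of $\chi$. Examples are $J$, $K_0$, and $ee^*/(e^*\Gamma e)$ for a unit eigenvector $e$ of $K$. Define
$$r_A=\frac{\operatorname{Re}v^*\Gamma Av}{v^*\Gamma v},\qquad Y_A=\Gamma(A-r_A)v,\qquad h_A=\operatorname{Re}\,(K_0v)^*Y_A.$$
The field $Y_A$ is tangent to the sphere, and
$$Y_Au=2(v^*Av-r_A),\qquad Y_Ay=2h_A,\qquad \operatorname{div}Y_A=\beta d(\langle\Gamma A\rangle-r_A)-Dr_A[\Gamma v].$$
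For Lipschitz $F$, the divergence theorem therefore gives
$$\beta d\,\pi_K\Big[F\Big(v^*Av-\langle\Gamma A\rangle-\frac{y\,h_A}s\Big)\Big]=\pi_K\big[Y_AF+F\,(Y_A\log\mathfrak Z-Dr_A[\Gamma v])\big].\tag{4.7}$$

*Step 2: removing $y$.* For $A=K_0$, the bracket on the left is $y(1-h_{K_0}/s)$. Its coefficient is bounded below on the support of $\chi$, since
$$h_{K_0}=\min_rv^*(K-r)^2\Gamma v\le v^*(K-\operatorname{Re}\zeta)^2\Gamma v=s-(\operatorname{Im}\zeta)^2v^*\Gamma v\le s-c.$$
Add (4.7) for $A$ with test $\chi F$ to (4.7) for $K_0$ with test $\chi Fh_A/(s-h_{K_0})$. The terms containing $y$ cancel. On the support of $\chi$, the quantities $Y_A$, $DY_A$, $Y_Au$, $K_0Y_{K_0}$, $h_A$ and $Y_{K_0}h_A$ are bounded. Hence
$$d\,\big|\pi_K[\chi F\,(v^*Av-\langle\Gamma A\rangle)]\big|\le C\pi_K\Big[1_{\operatorname{supp}\chi}\big(|Y_AF|+|Y_{K_0}F|+|F|(1+\|\nabla\log\mathfrak Z\|)\big)\Big].\tag{4.8}$$

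*Step 3: the covariance.* Take $F=1$ and $A=ee^*/(e^*\Gamma e)$, so that $\langle\Gamma A\rangle=1/d$. By Lemma 4.4 the right side of (4.8) is $O(d)$. With (4.6), this gives $\pi_K[|e^*v|^2]\le Ce^*\Gamma e$. By sign symmetry, $\pi_K[vv^*]$ is diagonal in an eigenbasis of $K$. This proves (4.2).

*Step 4: the balance.* Put $j=\langle\Gamma J\rangle$. Since $\Gamma=s\operatorname{Im}(K-\zeta)^{-1}/\operatorname{Im}\zeta$, we have $|j|\le C\epsilon(K)$. Take $A=J$, and take $F=\|Tv\|$ or $F=(v^*Jv-j)\|Tv\|$. Then $F$ and its two derivatives in (4.8) are bounded by a constant times
$$\|Tv\|+\|T\Gamma v\|+\|T\Gamma Jv\|+\|T\Gamma K_0v\|.$$
By (4.2), each term has $L^2(\pi_K)$ norm at most $C\|T\|_K$. By Cauchy–Schwarz and Lemma 4.4, the right side of (4.8) is at most $C\sqrt d\,\|T\|_K$. Remove $\chi$ by (4.6), and remove $j$ using $\pi_K[\|Tv\|]\le C\sqrt d\,\|T\|_K$. This proves (4.3). ∎

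## 5 Flatness below the scale $W^2$

We now return to the ring and sum the balance estimate along an arc.

**Theorem 5.1.** *Uniformly in $n\ge4$, $E\in I$ and the blocks involved,*
$$\mu_E[(\sqrt{p_k}-\sqrt{p_l})^2]\le C|k-l|,\qquad \mu_E[p_S]=2W(\rho(E)+o(1)).\tag{5.1}$$

*Proof.* Let $S=\{k,k+1\}$, $T=P_l\mathcal L$ and $t=v^*Jv$. By (2.4),
$$\mu_E[(\sqrt{p_k}-\sqrt{p_{k+1}})\sqrt{p_l}]=\mathbb E\,\pi_K\Big[\Big(\sqrt{\tfrac{1+t}2}-\sqrt{\tfrac{1-t}2}\Big)\|Tv\|\Big].$$
The difference of square roots is $t/\sqrt2+O(t^2)$ on $[-1,1]$. By Theorem 4.1, the modulus of the right side is at most
$$C\,\mathbb E\big[(d^{-1/2}+d^{1/2}\epsilon(K)+d\,1_{\epsilon(K)>\epsilon_0})\|T\|_K\big].$$
The first factor has $L^2$ norm $O(W^{-1/2})$ by Theorem 3.1. The second has $L^2$ norm $O(W^{1/2})$ by (2.3) and (2.4). So the expression is $O(1)$ for all $k,l$. Now telescope both terms of
$$(\sqrt{p_k}-\sqrt{p_l})^2=(\sqrt{p_k}-\sqrt{p_l})\sqrt{p_k}-(\sqrt{p_k}-\sqrt{p_l})\sqrt{p_l}.$$

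For the second claim, $\mu_E[p_S]=\mathbb E\pi_K[1]$ and $\pi_K[1]\le Cd$. Theorem 3.1 gives $\epsilon(K)\to0$ in probability. Theorem 2.1, applied to the last layer of $X_\Omega$, gives $\mathbb P(\|K\|>d^2)\to0$. Apply Lemma 4.3. ∎

One consequence is that mass does not gather on a few blocks:
$$\mu_E[p_k1_{p_k\ge4/t}]\le Ct\qquad(0<t\le n).\tag{5.2}$$
This is trivial for $t<4$. Otherwise, the average of $\sqrt{p_l}$ over $\lceil t\rceil$ consecutive blocks starting at $k$ is at most $t^{-1/2}$. On the event in (5.2), the average of $(\sqrt{p_k}-\sqrt{p_l})^2$ is therefore at least $p_k/4$. Now use (5.1).

**Remark 5.2 (Prescribed rank).** This remark is not used later. Take the complex Gaussian ring with $n=O(W)$ and a deterministic bulk rank, and let $\mathbb E^\sharp=\mathbb E[\frac n2p_S\,\cdot\,]$. Theorems 7.1 and 11.1 of [GR] provide a variable $j$ with
$$\mathbb E^\sharp j^2\le Cn^{-1/2}W^{-3/2},\qquad \Big|\mathbb E^\sharp\Big[\Big(\frac{p_k-p_{k+1}}{p_S}-j\Big)f\Big]\Big|\le\frac CW,$$
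for phase-invariant $f$ with bounded supremum and Lipschitz norms. Put
$$f_k=\sum_{r=1}^n\Big(\frac rn-\frac{n+1}{2n}\Big)p_{k+r},\qquad D=n\sum_k\Big(p_k-\frac1n\Big)^2.$$
Then $f_k-f_{k-1}=p_k-1/n$, so $D=n\sum_k(p_k-p_{k+1})f_k$. Also $f_k^2\le D$. Cyclic invariance gives $\mathbb E^\sharp D=\mathbb ED$ and
$$\mathbb ED\le Cn/W+C(n/W)^{3/4}(\mathbb ED)^{1/2}.$$
Hence $\mathbb ED\le Cn/W$, which implies the bound (1.2) at each bulk rank.

## 6 Decay above the scale $W^2$

This section proves exponential decay on a path with ports, with the exact prefactor of (2.3). We then transfer it to the ring and prove Theorem 1.2.

**Theorem 6.1.** *If $Q\subset\Omega$ is at distance at least $r$ from both ports, then*
$$\mathbb EZ_Q\le C\sqrt{W|Q|}\,e^{-cr/W}.$$
*The same holds if a real multiple of $P_Q$ is added to $H$.*

*Proof. Step 1: reduction to one port.* It suffices to treat one port. Label it $0$ and number the blocks consecutively. Give the other port the diagonal $-\omega$. The bonds are almost surely invertible, so the inverse exists for all $\omega\in\overline{\mathbb H}\cup\{\infty\}$ and is bounded in $\omega$. By the Poisson formula, it suffices to prove a bound uniform in real $\omega\ne0$.

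For such $\omega$ put $\Psi=\mathcal GP_0g$, where $g$ is an independent standard real Gaussian vector. For any matrix $T$, $\|T\|_{\rm HS}\le\sqrt3\,\mathbb E_g\|Tg\|$. As in (2.3), $\mathbb E\|P_Q\Psi\|^2\le CW|Q|$. Let $\Phi=\Psi$ if $\beta=2$, and let $\Phi$ be its real or imaginary part if $\beta=1$. It remains to show
$$\mathbb E\|P_Q\Phi\|\le Ce^{-cr/W}(\mathbb E\|P_Q\Phi\|^2)^{1/2}.\tag{6.1}$$

*Step 2: independent increments.* Eliminating blocks from the far end gives self-adjoint matrices $D_k$ such that, for $1\le k<r$,
$$D_k=A_k-E-\Sigma_k,\qquad \Sigma_k=B_kD_{k+1}^{-1}B_k^*,\qquad \Phi_{k+1}=-D_{k+1}^{-1}B_k^*\Phi_k.$$
Condition on $H'$, on $g$, and on all blocks except $(A_k,B_k)_{1\le k<r}$. Change variables to $(D_k,B_k)_{1\le k<r}$. The Jacobian is one. The vector $\Phi_1$ is determined by $D_1$, and we may assume it is nonzero.

Successively put $v_k=\Phi_k/\|\Phi_k\|$ and write $B_k^*v_k=e^{x_k}w_k$ with $\|w_k\|=1$. Then $v_{k+1}$ depends only on $w_k$ and $D_{k+1}$. Let $\mathcal F$ be generated by all coordinates other than $x_1,\dots,x_{r-1}$. Given $\mathcal F$, the pair $(A_k,B_k)$ depends only on $x_k$. So the $x_k$ are conditionally independent, with densities
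$$f_k(x)\propto\exp\Big\{\beta Wx-\frac{\beta W}{4a\vartheta}\|A_k-A_k'\|_{\rm HS}^2-\frac{\beta W}{2b\vartheta}\|B_k-B_k'\|_{\rm HS}^2\Big\}.$$
Here $A_k',B_k'$ are the non-Gaussian parts. Moreover $\|P_Q\Phi\|$ equals $e^{\sum_kx_k}$ times an $\mathcal F$-measurable factor.

*Step 3: good indices.* Fix a large $C_0$. Call $k$ good if $A_k,A_k',B_k,B_k'$ have norm at most $C_0$ and $\|\Sigma_kv_k\|\le2C_0+2$.

Suppose the four norm bounds hold at $k$ and at $k+1$. Then one of these indices is good. Indeed $\Sigma_k\Phi_k=-B_k\Phi_{k+1}$, so $k$ is good if $\|\Phi_{k+1}\|\le\|\Phi_k\|$. Otherwise $k+1$ is good, because
$$\Sigma_{k+1}\Phi_{k+1}=B_k^*\Phi_k+(A_{k+1}-E)\Phi_{k+1}.$$
On disjoint pairs of indices, the norm bounds hold independently, each with probability at least $1/2$. Hence
$$\mathbb E(1-c/W)^{\#\{\text{good }k\}}\le Ce^{-c'r/W}.\tag{6.2}$$

*Step 4: fluctuation of one increment.* Put $\Pi=v_kv_k^*$ and $\varepsilon=e^t-1$. Replacing $x_k$ by $x_k+t$ changes $B_k$ by $\varepsilon\Pi B_k$, and changes $A_k$ by
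$$\varepsilon(\Pi\Sigma_k+\Sigma_k\Pi)+\varepsilon^2\Pi\Sigma_k\Pi.$$
These matrices have rank at most two. So if $k$ is good at $x$, then $|(\log f_k)''|\le CW$ on $[x-1,x+1]$. With $t=2W^{-1/2}$, this gives $f_k(x)\le C(f_k(x+t)+f_k(x-t))$. For every $\mathcal F$-measurable $x_*$, integration gives
$$q_k:=\mathbb P(k\text{ good}\mid\mathcal F)\le C\,\mathbb P(|x_k-x_*|\ge W^{-1/2}\mid\mathcal F).$$
Choose $e^{2x_*}=\mathbb E[e^{2x_k}|\mathcal F]$. Then
$$\frac{\mathbb E[e^{x_k}|\mathcal F]}{\mathbb E[e^{2x_k}|\mathcal F]^{1/2}}=1-\frac12\mathbb E[(e^{x_k-x_*}-1)^2|\mathcal F]\le1-\frac{cq_k}W.$$
Multiply over $k$ and apply Cauchy–Schwarz:
$$(\mathbb E\|P_Q\Phi\|)^2\le\mathbb E\prod_k(1-cq_k/W)\cdot\mathbb E\|P_Q\Phi\|^2.$$
By conditional independence, the first factor is the left side of (6.2). This proves (6.1). ∎

*Proof of Theorem 1.2.* By Lemma 2.2(a), it suffices to prove each statement for $N^{-1}\mu_E$ in place of $\mathbf E_\Delta$. The first bound in (1.1) and the density are Theorem 5.1. So is (1.2), since Cauchy–Schwarz gives
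$$\Big(\sum_k\Big|p_k-\frac1n\Big|\Big)^2\le\Big(\frac1n\sum_{k,l}|p_k-p_l|\Big)^2\le\frac4n\sum_{k,l}(\sqrt{p_k}-\sqrt{p_l})^2.$$

Let $Q$ be at distance at least $r$ from $S$. By (2.4) and Theorems 4.1 and 3.1,
$$\mu_E[\sqrt{p_Sp_Q}]\le C\sqrt W\,\mathbb E\big[(1+\sqrt W1_{\epsilon(K)>\epsilon_0})(1+\|V\|)Z_Q\big]\le C\sqrt W\,\|Z_Q\|_{L^{4/3}}.$$
Interpolating between (2.3) and Theorem 6.1 gives
$$\mu_E[\sqrt{p_Sp_Q}]\le CW\sqrt{|Q|}\,e^{-cr/W}.\tag{6.3}$$
Taking $Q=\{l\}$ proves the second bound in (1.1). The case $l\in S$ is Lemma 2.2(b).

For the first bound in (1.3), use
$$\sum_{|k-l|\le r}p_kp_l\le\frac{4(2r+1)}t+\sum_lp_l1_{p_l\ge4/t}$$
and (5.2), with $t=\min(n,\sqrt{rW})$.

For the second, we may assume $W\le r\le n$. Let $Q=\{l:|k-l|\ge r\}$. Summing (6.3) over shells of width $W$ gives $\mu_E[\sqrt{p_kp_Q}]\le CW^{3/2}e^{-cr/W}$. Now
$$p_kp_Q\le2t^{-1/2}\sqrt{p_kp_Q}+p_k1_{p_k\ge4/t}.$$
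Take $t=We^{-cr/W}$, use (5.2), and sum over $k$. ∎

## 7 The sine phase

We prove Theorem 1.1(i) by showing that the counting function of the ring agrees, with high probability, with that of the exposed pair.

*Proof of Theorem 1.1(i).* Put $\tau=n/W$ and $F=|1-\frac n2p_S|$. By (5.1), Lemma 2.2(b) and Cauchy–Schwarz, $\mu_e|p_k-p_l|\le C\sqrt{nW}$ at every bulk energy $e$. Averaging over $l$ gives $\mu_e[F]\le CN\sqrt\tau$.

*Step 1: shifting the pair.* Let $x=O(W^{-1})$. Given $H'$, the law of $H-xP_S$ has a density $\mathcal R_x$ with respect to that of $H$. Only $2W$ Gaussians, of variance of order $1/W$, are shifted. So $\mathcal R_x^2\le C\mathcal R_{2x}$. By Lemma 2.2(b) for the shifted matrix, $\mu_e[\mathcal R_{2x}F]\le CN$. Cauchy–Schwarz now gives
$$\mu_{H-e-xP_S}[F]=\mu_e[\mathcal R_xF]\le CN\tau^{1/4}.$$

*Step 2: interpolation.* Fix $u\in\mathbb R$ and put
$$M_t=H-E-(1-t)\frac u{N\rho}-t\frac u{d\rho}P_S,\qquad \dot M_t=\frac u{N\rho}\Big(1-\frac n2P_S\Big).$$
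Step 1 and Lemma 2.2(c) give
$$\mathbb P\big(\mathcal N_-(M_0)\ne\mathcal N_-(M_1)\big)\le C_u\tau^{1/4}.$$
The difference $\mathcal N_-(M_0)-\mathcal N_-(H-E)$ is the signed number of points $u_\alpha$ between $0$ and $u$. Inertia is additive under Schur complementation. So $\mathcal N_-(M_1)-\mathcal N_-(H-E)$ is the same count for the eigenvalues of $d\rho(K+G)$.

As in the proof of Theorem 5.1, Lemma 4.3 applies to $K$ with probability tending to one. Thus these counts converge to those of the sine process, jointly for finitely many $u$. By (1.2), all marks in a bounded window tend to Lebesgue measure in total variation, in probability. ∎

## 8 The Poisson phase

For an arc $Q$ and $u\in\mathbb R$, define the spectral shift
$$\mathsf n_Q(u)=\mathcal N_-\Big(H-E-\frac u{N\rho}P_Q\Big)-\mathcal N_-(H-E).$$
We first show that it is local. We then identify it with the number of eigenvalues whose eigenvectors lie in $Q$.

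**Theorem 8.1.** *Let $\Omega$ be $Q$ extended by $r$ blocks on each side, and suppose $\Omega^c$ has at least $2L+3$ blocks. Outside an event of probability $C|u|^{1/2}e^{-cr/W}$, the variable $\mathsf n_Q(u)$ equals a function of the rows of $H$ in $\Omega$.*

### 8.1 Locality of the spectral shift

Let $Y$ be the Schur complement of $H_{\Omega^c}-E$ on its two end blocks $\partial$. It is independent of the rows in $\Omega$. The next bound plays the role of the collar estimates of [GR, Section 23], and it needs no assumption on $X$.

**Lemma 8.2.** *For every deterministic self-adjoint $X$ on $\partial$ and every vector $f$,*
$$\mu_{X+Y}\big[|f^*(X-z)v|^2\big]\le C\|f\|^2.$$

*Proof.* We may assume that $f$ is supported on one end block $k$, with $k+1\in\Omega^c$. Put $M=H_{\Omega^c}-E+X$. By Lemma 2.2(b), the left side is $\mu_M[|f^*(X-z)\psi_\partial|^2]$. Row $k$ of $M\psi=0$ reads
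$$P_k(X-z)\psi_\partial=-(A_k-E+z)\psi_k-B_k\psi_{k+1}.\tag{8.1}$$

Eliminate, and condition on, all blocks outside $\{k,\dots,k+2L+1\}$. This leaves some self-adjoint term $X'$ on the two ends of that arc. Apply Lemma 2.2(b) again, on the central pair $S$. A null vector cannot vanish on $S$ unless (8.1) vanishes, because the bonds are invertible.

Here $K=X'^{(L)}+V-E$. On the arc, the extension of $v$ is $\mathcal GP_S(X'^{(L)}-z)v$, where $\mathcal G$ is the inverse of a system (S1). By (8.1) and Theorem 4.1, the left side of the lemma is at most
$$C\|f\|^2\,\mathbb E\big[(1+d\,1_{\epsilon(K)>\epsilon_0})(1+\|A_k\|+\|B_k\|)^2\|\mathcal G\|^2(1+\|V\|)^2\big].$$
Theorem 3.1(b) and Lemma 3.2(a) bound this expectation. ∎

**Lemma 8.3.** *For deterministic self-adjoint $X_0,X_1$ there is an integer $j$ such that*
$$\mathbb P\big(\mathcal N_-(X_1+Y)-\mathcal N_-(X_0+Y)\ne j\big)\le C\|(X_1-z)^{-1}-(X_0-z)^{-1}\|_1,$$
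*where $\|\cdot\|_1$ is the trace norm.*

*Proof. Step 1: a short path.* The matrices $U_l=1+2i\operatorname{Im}z\,(X_l-z)^{-1}$, $l=0,1$, are unitary. Let $i\Theta$ be the principal logarithm of $U_0^{-1}U_1$, so that $\|\Theta\|_1\le\frac\pi2\|U_1-U_0\|_1$. Put $U_t=U_0e^{it\Theta}$. If $\beta=1$, then $U_t$ is symmetric, being a linear combination of the symmetric matrices $U_0(U_0^{-1}U_1)^l$.

By analyticity, $U_t-1$ is singular at only finitely many $t\in(0,1)$. At all other times, $U_t$ corresponds to a self-adjoint $X_t$, and
$$\dot X_t=-\frac1{2\operatorname{Im}z}(X_t-\bar z)\Theta(X_t-z).$$
Apply Lemma 8.2 to the eigenvectors of $\Theta$, and then Lemma 2.2(c). Outside an event of probability $C\|\Theta\|_1$, the matrix $X_t+Y$ is invertible at every nonexceptional time.

*Step 2: exceptional times.* For self-adjoint $X,X'$, the resolvent identity gives
$$\|(X+Y-z)^{-1}-(X'+Y-z)^{-1}\|\le C(1+\|Y\|)^2\|(X-z)^{-1}-(X'-z)^{-1}\|.$$
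So $(X_t+Y-z)^{-1}$ extends continuously across an exceptional time. Each eigenvalue of $X_t+Y$ either diverges there or has a finite limit. The finite limits are the same on both sides. They are almost surely nonzero, since $Y$ has an independent Gaussian scalar part.

By Weyl's inequality, the number of eigenvalues that tend to $-\infty$ on either side is the same as for $X_t$. Hence the jump of $\mathcal N_-(X_t+Y)$ does not depend on $Y$. Let $j$ be the sum of these jumps. ∎

*Proof of Theorem 8.1.* Put $x=u/(N\rho)$. Let $X_l$ and $\mathcal G_l$ be the matrices $X_\Omega$ and $\mathcal G_\Omega$ for $H-lxP_Q$, $l=0,1$. By additivity of inertia,
$$\mathsf n_Q(u)=\mathcal N_-(H_\Omega-E-xP_Q)-\mathcal N_-(H_\Omega-E)+\mathcal N_-(X_1+Y)-\mathcal N_-(X_0+Y).$$
Also $(X_1-z)^{-1}-(X_0-z)^{-1}=xP_\partial\mathcal G_1P_Q\mathcal G_0P_\partial$. By (2.3), Theorem 6.1 and Cauchy–Schwarz,
$$\mathbb E\|(X_1-z)^{-1}-(X_0-z)^{-1}\|_1^{1/2}\le C(|x|W|Q|)^{1/2}e^{-cr/W}\le C|u|^{1/2}e^{-cr/W}.$$
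Apply Lemma 8.3 conditionally on the rows in $\Omega$, with $j$ the least conditional mode, and use $\min(1,t)\le\sqrt t$. ∎

### 8.2 Proof of Theorem 1.1(ii)

Let $n/W\to\infty$.

*Step 1: subsequential limits.* By Theorem 2.1, $\Xi_W$ is tight and its local counts are uniformly integrable. Let $\Xi$ be a subsequential limit. By the second bound in (1.3), its marks are point masses. So we regard $\Xi$ as a point process on $\mathbb R\times\mathbb T$. By the density in (5.1), its intensity is $du\,dx$.

*Step 2: identifying the spectral shift.* Fix a closed arc $\mathcal Q\subset\mathbb T$ and let $Q=\{k:k/n\in\mathcal Q\}$. Put $\mathsf H=N\rho(H-E)$, and let $\Pi$ be its spectral projection on $[-|u|-1,|u|+1]$. For each eigenvector in this window, let $e_\alpha\in\{0,1\}$ be the integer nearest to its mass on $Q$. Put
$$P'=\sum_\alpha e_\alpha\psi_\alpha\psi_\alpha^*+(1-\Pi)P_Q(1-\Pi).$$
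By Step 1,
$$\|P_Q-P'\|^2\le4\sum_\alpha\min\big(p_Q(\psi_\alpha),1-p_Q(\psi_\alpha)\big)\to0$$
in probability.

The matrix $\mathsf H-uP'$ commutes with $\Pi$. On $\operatorname{Ran}\Pi$ its eigenvalues are $u_\alpha-ue_\alpha$. On the complement it has no eigenvalue in $(-1,1)$, and it has the same inertia as $\mathsf H$. Almost surely, $\Xi$ has no point at energy $0$ or $u$. So by Weyl's inequality, $\mathsf n_Q(u)$ converges, jointly with $\Xi_W$, to
$$\Xi([0,u)\times\mathcal Q)\quad\text{if }u>0,\qquad -\Xi([u,0)\times\mathcal Q)\quad\text{if }u<0.$$

*Step 3: independence.* Take finitely many disjoint closed arcs. Apply Theorem 8.1 with $r=\lfloor\varepsilon n\rfloor$, where $\varepsilon$ is so small that the extended arcs stay separated. Since $r/W\to\infty$, the restrictions of $\Xi$ to these arcs are independent. By the intensity, the same holds for arcs that share only endpoints.

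*Step 4: the Poisson law.* Divide $\mathbb T$ into $q$ equal arcs, and fix $u>0$. For one arc, $\mathsf n_Q(u)-\mathsf n_Q(-u)$ counts the eigenvalues of the Schur complement of $H-E$ on $Q$ in an interval of length $2u/(N\rho)$. Theorem 2.1 applies to this matrix, which has dimension $W|Q|$. By Fatou's lemma, the second factorial moment of $\Xi([-u,u)\times\mathcal Q)$ is $O(q^{-2})$.

Hence, for continuous $f\ge0$ supported in $(-u,u)\times\mathbb T$,
$$\mathbb Ee^{-\Xi(f)}=\prod_{i=1}^q\Big(1-\iint_{\mathbb R\times\mathcal Q_i}(1-e^{-f})+O(q^{-2})\Big)\xrightarrow[q\to\infty]{}\exp\Big\{-\iint(1-e^{-f})\Big\}.$$
Thus $\Xi=\Xi_\infty$ in law.

*Step 5: necessity.* Suppose $n/W\to\tau<\infty$ along a subsequence. If $\tau=0$, the limit is $\Xi_0$. If $\tau>0$, apply the first bound in (1.3) with $r=\varepsilon n$, and let $\varepsilon\to0$. It shows that the marks of every limit have no atoms. In neither case is the limit $\Xi_\infty$. ∎

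## 9 Removing the Gaussian component

We prove Theorem 1.3 by the moment comparison method [TV, EYY], with the interpolation of [KY]. The only further input is the following local law.

**Theorem 9.1** ([ER, Theorem 3.3]; admissibility of our variance profile is checked in [GR, Lemma 3.3]). *Consider a block ring with diagonal variance $a/W$ and dimension $N_0\le W^{2-c}$. Let $w$ be a bulk spectral parameter with $N_0^{-1+c}\le\eta=\operatorname{Im}w\le1$, and put $\ell=\min(N_0,W/\sqrt\eta)$. For all fixed $\varepsilon,D>0$ and large $W$, the resolvent $R$ satisfies, with probability at least $1-W^{-D}$,*
$$|R_{xy}(w)-m_{\rm sc}(w)\delta_{xy}|\le W^\varepsilon(\ell\eta)^{-1/2}(1+|x-y|/\ell)^{-D}.$$

Here $m_{\rm sc}$ is the semicircle Stieltjes transform. The constants depend on the entry law only through its moment bounds.

*Proof of Theorem 1.3. Step 1: matching seven moments.* Since $\mathsf Z$ has at least four points of support, the matrix $(\mathbb E\mathsf Z^{i+j})_{0\le i,j\le3}$ is positive definite. Let $\mathsf N$ be a standard Gaussian. Ask that $\widetilde{\mathsf Z}=\sqrt{1-\vartheta}\,\mathsf Z'+\sqrt\vartheta\,\mathsf N$ share its first seven moments with $\mathsf Z$. This prescribes the first seven moments of $\mathsf Z'$.

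For small fixed $\vartheta$, their Hankel matrix is still positive definite. Gauss quadrature then gives a four-point law $\mathsf Z'$ with these moments. The ring $\widetilde H$ built from $\widetilde{\mathsf Z}$ is Gaussian divisible, with parameter $\vartheta/2$.

Let $H_t$ be the ring in which each real coordinate is independently taken from $\widetilde H$ with probability $t$, and from $H$ otherwise.

*Step 2: resolvent entries.* Fix a small $\varepsilon>0$ and put $n_0=\lfloor W^{1-\varepsilon/4}\rfloor$. If $n\le n_0$, Theorem 9.1 bounds all resolvent entries of $H_t$ by $W^\varepsilon$ at height $W^\varepsilon/N$.

If $n>n_0$, use the height $W^{-2+\varepsilon}$. Close the $n_0$ blocks centered at a site $x$ into a ring, using an independent bond. For this ring $\ell=W^{2-\varepsilon/2}$, which is smaller than $n_0W$ by a power of $W$. So row $x$ of its resolvent is $O(W^{-D})$ on the two end blocks. The resolvent identity transfers the bound $W^\varepsilon$ to row $x$ for $H_t$.

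By the Ward identity, $\eta\max_{x,y}|R_{xy}|$ is nondecreasing in $\eta$. So at heights of order $1/N$, with probability $1-O(W^{-D})$,
$$\max_{x,y}|R_{xy}|\le\Lambda:=CW^{2\varepsilon}\max(1,n/W)\le CW^{1/10+2\varepsilon}.$$
Since $\Lambda$ is smaller than $W^{1/2}$ by a power of $W$, this bound persists, up to a factor two, when one coordinate is changed by $O(W^{-1/2+\varepsilon})$.

*Step 3: comparison.* Let $\mathcal Z=\sum_\alpha\delta_{u_\alpha}\otimes\nu_\alpha$. Let $F$ be a smooth function, with bounded derivatives, of finitely many variables
$$\iint\operatorname{Im}\frac1{u-w_j}\,q_j(x)\,\mathcal Z(du,dx),\qquad w_j\in\mathbb H,\quad q_j\in C(\mathbb T).\tag{9.1}$$
Each variable equals $(N\rho)^{-1}\operatorname{Im}\operatorname{Tr}(\mathsf qR)$, with $\mathsf q$ a bounded diagonal matrix and $R$ at height of order $1/N$. The Ward identity gives $|(R\mathsf qR)_{xy}|\le CN\Lambda$. So the eighth derivative of $F$ in one coordinate is $O(\Lambda^8)$. Exceptional events are handled by $\|R\|\le CN$.

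There are $O(NW)$ coordinates, and seven moments match. Taylor's formula gives
$$\Big|\frac d{dt}\mathbb EF(H_t)\Big|\le CNW\cdot W^{-4}\Lambda^8\le CW^{-1/10+16\varepsilon}\to0.$$

*Step 4: the marked process.* Thus the variables (9.1) have asymptotically the same joint law for $H$ and $\widetilde H$. In particular $\sum_\alpha(1+u_\alpha^2)^{-1}$ is tight for both, by Theorem 2.1. Finite combinations of Poisson kernels approximate every $f\in C_c(\mathbb R)$ in the norm $\sup_u(1+u^2)|f(u)|$. So $\mathcal Z$ has the same subsequential vague limits for both matrices.

By Theorem 2.1 for $\widetilde H$, the spectral marginal of any such limit is a simple point process. The limit of $\mathcal Z$ therefore determines the mark of each point. Hence $\Xi_W$ has the same subsequential limits for $H$ and $\widetilde H$, and Theorem 1.1 applies. ∎

## References

[And58] P. W. Anderson, Absence of diffusion in certain random lattices, *Phys. Rev.* 109 (1958).

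[BCN] H. Berestycki, L. Caffarelli, L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains, *Ann. Scuola Norm. Sup. Pisa* 25 (1997).

[BEYY] P. Bourgade, L. Erdős, H.-T. Yau, J. Yin, Universality for a class of random band matrices, *Adv. Theor. Math. Phys.* 21 (2017).

[CMI90] G. Casati, L. Molinari, F. Izrailev, Scaling properties of band random matrices, *Phys. Rev. Lett.* 64 (1990).

[CPSS] G. Cipolloni, R. Peled, J. Schenker, J. Shapiro, Dynamical localization for random band matrices up to $W\ll N^{1/4}$, *Comm. Math. Phys.* 405 (2024).

[Dro] R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.

[ER] L. Erdős, V. Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.

[ESY] L. Erdős, B. Schlein, H.-T. Yau, Wegner estimate and level repulsion for Wigner random matrices, *Int. Math. Res. Not.* (2010).

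[EYY] L. Erdős, H.-T. Yau, J. Yin, Bulk universality for generalized Wigner matrices, *Probab. Theory Related Fields* 154 (2012).

[FM91] Y. V. Fyodorov, A. D. Mirlin, Scaling properties of localization in random band matrices: a $\sigma$-model approach, *Phys. Rev. Lett.* 67 (1991).

[FZ] J. Fan, G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.

[GR] P. Ghosal, G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.

[KY] A. Knowles, J. Yin, Anisotropic local laws for random matrices, *Probab. Theory Related Fields* 169 (2017).

[LSY] B. Landon, P. Sosoe, H.-T. Yau, Fixed energy universality of Dyson Brownian motion, *Adv. Math.* 346 (2019).

[PSSS] R. Peled, J. Schenker, M. Shamis, S. Sodin, On the Wegner orbital model, *Int. Math. Res. Not.* (2019).

[Sch] J. Schenker, Eigenvector localization for random band matrices with power law band width, *Comm. Math. Phys.* 290 (2009).

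[SS] M. Shcherbina, T. Shcherbina, Universality for 1d random band matrices, *Comm. Math. Phys.* 385 (2021).

[TV] T. Tao, V. Vu, Random matrices: universality of local eigenvalue statistics, *Acta Math.* 206 (2011).

[Yin] J. Yin, The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume, arXiv:2611.09776.

[YY] H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
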